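\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand\Om{\Omega}
\newcommand\om{\omega}
\newcommand\x{\times}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\de{\delta}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\wo{\setminus}
\newcommand\sub{\subseteq}
\newcommand\dd{\partial}
\newcommand\HH{\mathcal{H}}
\newcommand\G{\mathcal{G}}
\newcommand\X{\mathcal{X}}
\newcommand\id{\operatorname{id}}
\newcommand\supp{\operatorname{supp}}
\newcommand\sign{\operatorname{sign}}
\newcommand\vol{\operatorname{vol}}
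\newcommand\Int{\operatorname{Int}}
\newcommand\Diff{\operatorname{Diff}_0}
\newcommand\dsq{D_{\operatorname{sq}}}

\begin{document}

\title[Squeezability and flexibility of negligible sets]{Arbitrary symplectic squeezability and Hamiltonian flexibility for critically negligible sets without rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove that every subset of $\R^{2n}$ of vanishing $n$-dimensional Hausdorff measure has a neighbourhood that symplectically embeds into an arbitrarily small ball. This removes the rectifiability and boundedness hypotheses from a theorem of Guggisberg and Ziltener and answers a question of Swoboda and Ziltener.

For a closed set of vanishing $n$-dimensional measure in any symplectic $2n$-manifold we prove more. On such a set the time-1 map of any compactly supported smooth isotopy is a uniform limit of Hamiltonian diffeomorphisms whose Hofer norms tend to zero. Hence the set is not a barrier. This proves a conjecture of Guggisberg and Ziltener in a stronger form. For $n\geq2$ the exponent $n$ is optimal in all of these results.
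\end{abstract}

\maketitle
\tableofcontents

\section{Main results and an application regarding nonbarriers}\label{sec:main}

Versions of the following question were studied by J.~Swoboda and F.~Ziltener \cite{SZ} and by Y.~Guggisberg and F.~Ziltener \cite{GZ}.

\begin{q}\label{q:small} Below which Hausdorff dimension do the subsets of a symplectic manifold cease to be symplectically rigid?
\end{q}

We answer it for squeezing, barriers, and displacement. Throughout, $n\geq1$ and manifolds have no boundary. We write $B^k_r\sub\R^k$ for the open ball of radius $r$ around $0$ and $\HH^s$ for the $s$-dimensional outer Hausdorff measure.

\begin{defi}[negligibility, embedding of a subset] A subset $A$ of a Riemannian manifold is \emph{$s$-negligible} if $\HH^s(A)=0$. A \emph{null set} in $\R^k$ is a set of Lebesgue measure zero. A subset of a symplectic manifold \emph{symplectically embeds} into $M'$ if one of its open neighbourhoods does.
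\end{defi}

As in \cite{GZ}, the $n$-negligible subsets of a symplectic $2n$-manifold are also called \emph{critically negligible}.

\subsection*{Arbitrary symplectic squeezing for every critically negligible set}

In \cite{GZ} a set $A\sub\R^{2n}$ is called \emph{arbitrarily squeezable} if, for every nonempty symplectic $2n$-manifold $M'$, some symplectic map from a neighbourhood of $A$ to $M'$ is injective on $A$. That article poses the following instance of Question \ref{q:small}.

\begin{q}\label{q:sq} What is the infimum $\dsq$ of the Hausdorff dimensions of those subsets of $\R^{2n}$ that fail to be arbitrarily squeezable?
\end{q}

For $n\geq2$ it was known that $2\leq\dsq\leq n$, by \cite{SZ}. The squeezing theorem of \cite{GZ} states that an $n$-negligible set is arbitrarily squeezable, provided that it is bounded and countably $n$-rectifiable. Our first main result dispenses with both provisos, and it yields a map that is injective on a whole neighbourhood.

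\begin{thm}[arbitrary squeezing for every critically negligible set]\label{thm:squeeze} Every $n$-negligible subset of $\R^{2n}$ symplectically embeds into every nonempty symplectic manifold of dimension $2n$.
\end{thm}

The set may be unbounded, dense, or non-Borel. The special case of compact sets answers both parts of Question (B) in \cite{SZ}.

\begin{rmk}[sharpness]\label{rmk:sharp} Let $n\geq2$. By \cite[Theorem 1]{SZ} some compact subset of $\R^{2n}$, the union of a closed Lagrangian submanifold and a smooth image of $S^2$, does not symplectically embed into $B^2_1\x\R^{2n-2}$. It is not arbitrarily squeezable, since a local diffeomorphism that is injective on a compact set is injective near it. This set has finite $\HH^n$-measure. Hence Theorem \ref{thm:squeeze} fails if ``$\HH^n(A)=0$'' is weakened to ``$\HH^n(A)<\infty$''.
\end{rmk}

Theorem \ref{thm:squeeze} and Remark \ref{rmk:sharp} settle Question \ref{q:sq}.

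\begin{cor}[minimal dimension of a nonsqueezable set] For every $n\geq2$ we have $\dsq=n$.
\end{cor}

We deduce Theorem \ref{thm:squeeze} from a result that also covers some sets of dimension $2n$. We write points of $\R^{2n}=\R^n\x\R^n$ as $(q,p)$ and use the form $\sum_i dq_i\wedge dp_i$.

\begin{thm}[squeezing a set with a null Lagrangian projection]\label{thm:shadow} For every null set $K\sub\R^n$ and every $R>0$, the set $K\x B^n_R$ symplectically embeds into every nonempty symplectic manifold of dimension $2n$.
\end{thm}

One consequence is that at the critical dimension, unrectifiability is itself a source of flexibility.

\begin{cor}[squeezing a purely unrectifiable set]\label{cor:unrect} Let $A\sub\R^{2n}$ be bounded, $\HH^n$-measurable, and purely $n$-unrectifiable, with $\HH^n(A)<\infty$. Then $A$ symplectically embeds into every nonempty symplectic manifold of dimension $2n$.
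\end{cor}

The embedding in Theorem \ref{thm:shadow} is the cotangent lift of the following map.

\begin{thm}[expanding embedding of a null set]\label{thm:expand} For every null set $K\sub\R^n$ and every $r>0$ there exist an open set $V\supseteq K$ and a smooth embedding $g:V\to B^n_r$ such that
\[|dg(x)\xi|\geq r^{-1}|\xi|,\qquad\forall x\in V,\ \xi\in\R^n.\]
\end{thm}

The proof has two stages. First, a solution of a Monge--Amp\`ere equation gives a map that almost does not contract and has a large Jacobian along $K$. It may stretch only one direction. In the second stage we distribute this stretching evenly over all directions by means of shears. A shear can be imitated by a $C^0$-small sawtooth map, except near finitely many parallel hyperplanes, which we call \emph{walls}. We choose the walls such that they meet $K$ in $(n-1)$-negligible sets. By induction on $n$ we can then expand $K$ so strongly near the walls that the failure of the sawtooth map does no harm.

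\subsection*{Hamiltonian flexibility of a closed critically negligible set}

Let $(M,\om)$ be a symplectic manifold of dimension $2n$, with a Riemannian distance function $d$. We denote by $\Diff(M)$ the group of time-1 maps of compactly supported smooth isotopies of $M$ starting at $\id$. For $H\in C^\infty_c([0,1]\x M)$ we denote by $\phi_H^t$ its Hamiltonian flow and put $\Vert H\Vert:=\int_0^1(\sup H_t-\inf H_t)\,dt$. The second main result is the following.

\begin{thm}[Hamiltonian approximation on a critically negligible set]\label{thm:approx} Let $A\sub M$ be closed and $n$-negligible, $\psi\in\Diff(M)$, and $\eps>0$. There exists $H\in C^\infty_c([0,1]\x M)$ such that
\[\Vert H\Vert<\eps,\qquad d\big(\phi_H^1(x),\psi(x)\big)<\eps,\quad\forall x\in A.\]
\end{thm}

The proof again uses sawtooth functions, walls, and induction on $n$. It is logically independent of Theorem \ref{thm:expand}.

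\begin{cor}[Hamiltonian squeezing with small energy]\label{cor:ham} Let $A\sub\R^{2n}$ be compact and $n$-negligible, $U\sub\R^{2n}$ nonempty and open, and $\eps>0$. There exists a compactly supported $H$ with $\Vert H\Vert<\eps$ and $\phi_H^1(A)\sub U$.
\end{cor}

\begin{rmk}[displacement energy, closedness]\label{rmk:displ} In \cite{GZ} it is also asked how small the Hausdorff dimension of a set with positive displacement energy can be. Here the energy of $A$ is the infimum of $\Vert H\Vert$ over all $H$ with $\phi_H^1(A)\cap A=\emptyset$. For compact subsets of $\R^{2n}$ the answer is $n$, by Corollary \ref{cor:ham} and the positivity of this energy for closed Lagrangian submanifolds \cite{Che}.

For arbitrary subsets the answer is $0$. Indeed, let $(x_i)$ be a dense sequence in $B:=B^{2n}_1$ and
\[A:=B\cap\bigcap_{k\geq1}\bigcup_{i\geq1}\big(x_i+B^{2n}_{2^{-i-k}}\big).\]
This is a dense $G_\de$-subset of $B$ of Hausdorff dimension $0$. By Baire's theorem a homeomorphism that displaces $A$ also displaces $B$, and $B$ has positive displacement energy \cite{Hof}. In particular, Theorem \ref{thm:approx} needs the hypothesis that $A$ is closed.
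\end{rmk}

\subsection*{Application: Closed critically negligible sets are nonbarriers}

A closed set $A\sub M$ is a \emph{barrier} if the Gromov width of $M\wo A$ is smaller than that of $M$.

\begin{cor}[nonbarriers]\label{cor:barrier} Let $A\sub M$ be closed and $n$-negligible, $C\sub M$ a smoothly embedded closed $2n$-ball, and $\eps>0$. There exists a compactly supported $H$ with $\Vert H\Vert<\eps$ and $\phi_H^1(A)\cap C=\emptyset$. Consequently, $M\wo A$ and $M$ have the same Gromov width.
\end{cor}

The conjecture in \cite[Section 1]{GZ} asserts that $B^{2n}_1\wo A$ has Gromov width $\pi$ if $A$ is relatively closed and either countably $(n-1)$-rectifiable, or countably $n$-rectifiable and $(n-1)$-negligible. In both cases $A$ is $n$-negligible. Hence Corollary \ref{cor:barrier} proves the conjecture. It also allows one more dimension, needs no rectifiability, and applies to every symplectic manifold.

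\begin{rmk}[sharpness] P.~Biran \cite{Bir} showed that removing $\mathbb{RP}^n$ from $\mathbb{CP}^n$ halves the Gromov width. It follows that the Lagrangian disk $B^{2n}_1\cap(\R^n\x\{0\})$ is a barrier in $B^{2n}_1$. Hence Corollary \ref{cor:barrier} and Theorem \ref{thm:approx} fail for sets of finite $\HH^n$-measure.
\end{rmk}

\subsection*{Conclusion} In the situations above the threshold for flexibility is the vanishing of $\HH^n$, however irregular the set is. Our results are qualitative. We do not prove a bound for the size of the target ball in terms of the $n$-dimensional Hausdorff content of a non-negligible set.

\subsection*{Organization of this article} Section \ref{sec:rel} discusses earlier work and the origin of some ingredients. Section \ref{sec:proofs} contains the proofs. A lemma on infinite concatenations of isotopies is proved in the appendix.

\section{Related results}\label{sec:rel}

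\subsection*{Results related to Theorems \ref{thm:squeeze}, \ref{thm:shadow}, and \ref{thm:expand}}
The closest earlier result is the squeezing theorem of \cite{GZ}. It is proved by folding and then removing double points with generic translations. Remark \ref{rmk:displ} shows that the second step is unavailable without rectifiability. In \cite{SZ} every $2$-negligible set is embedded into arbitrarily thin cylinders by a two-dimensional Moser argument.

Estimating symplectic size through the measure of a Lagrangian projection is an idea of C.~Viterbo \cite{Vit1}, who related it to the Alexandrov--Bakelman--Pucci estimate. The vanishing of the displacement energy of a \emph{compact} $n$-negligible subset of $\R^{2n}$ can already be obtained along these lines, e.g.~from \cite[Lemma 2.1]{Hu}. We do not claim it as new.

Theorem \ref{thm:expand} is a version for null sets of L.~Guth's \emph{sponge problem} (see \cite{Gut}). That problem asks whether every open set of sufficiently small volume has an expanding embedding into the unit ball. We do not settle it for open sets. Maps with a large Jacobian on a given small planar set were constructed in \cite{FK}, see also \cite{ACP}. Our first stage is a variant of this theme based on standard Monge--Amp\`ere theory. The use of sawtooth functions and of a decomposition into elementary deformations comes from convex integration \cite{Gro2}.

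\subsection*{Results related to Theorem \ref{thm:approx} and Corollary \ref{cor:barrier}}
A.~Katok \cite{Kat} showed that Hamiltonian diffeomorphisms are very flexible once a set of small volume is discarded. For subcritical isotropic disks there are quantitative $h$-principles, see L.~Buhovsky and E.~Opshtein \cite{BO}. Displacement with small energy from non-coisotropic sets was studied by M.~Usher \cite{Ush} and Viterbo \cite{Vit2}. The latter article also argues by induction on the dimension via symplectic reduction.

K.~Sackel, A.~Song, U.~Varolgunes, and J.~J.~Zhu \cite[Theorem 1.4]{SSVZ} proved the following for $n=2$. If $E$ is closed, $R>1$, and $B^{2n}_R\wo E$ symplectically embeds into $B^2_1\x\R^{2n-2}$, then $E$ has lower Minkowski dimension at least $2$. Corollary \ref{cor:barrier} and Gromov's nonsqueezing theorem \cite{Gro1} give the stronger conclusion $\HH^n(E)>0$, for every $n$. They do not recover the explicit bound on the Minkowski content in \cite{SSVZ}. Barriers consisting of symplectic subspaces of codimension two were found by P.~Haim-Kislev, R.~Hind, and Y.~Ostrover \cite{HHO}.

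\section{Proofs of the main results}\label{sec:proofs}

We will often use that smooth maps defined on open sets preserve $s$-negligibility.

\subsection*{Proofs of Theorems \ref{thm:squeeze} and \ref{thm:shadow} and Corollary \ref{cor:unrect}}

\begin{proof}[Proof of Theorem \ref{thm:shadow}] Let $r>0$ and let $g:V\to B^n_r$ be as in Theorem \ref{thm:expand}. The cotangent lift
\[(q,p)\mapsto\big(g(q),(dg(q)^{-1})^Tp\big)\]
symplectically embeds $V\x B^n_R$ into $B^n_r\x B^n_{rR}$. Since $r$ is arbitrary, Darboux's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squeeze}] Choose a diffeomorphism $f:\R\to(-1,1)$. The map given by $(q_i,p_i)\mapsto\big(q_i/f'(p_i),f(p_i)\big)$, $i=1,\ldots,n$, is a symplectomorphism from $\R^{2n}$ onto $\R^n\x(-1,1)^n$. The image of the given set is $n$-negligible, so its projection $K$ to the $q$-space is null. This image lies in $K\x B^n_{\sqrt n}$, and Theorem \ref{thm:shadow} applies.
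\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unrect}] By a theorem of R.~Hovila \cite[Theorem 4.1]{Hov}, an $\HH^n$-measurable purely $n$-unrectifiable subset of $\R^{2n}$ of finite $\HH^n$-measure has an $n$-negligible orthogonal projection to almost every Lagrangian subspace. We move one such subspace to $\R^n\x\{0\}$ by a unitary map and apply Theorem \ref{thm:shadow}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:expand}}

For the induction we need isotopies and arbitrary Riemannian metrics. Metrics are compared as quadratic forms. We write $U'\Subset U$ if $U'$ has compact closure in $U$. Let $\Om\sub\R^n$ be open and $K\sub\Om$.

\begin{defi}[move] A \emph{move of $K$ in $\Om$} is a smooth family of embeddings $g_t:V\to\Om$, $t\in[0,1]$, with the following properties:
\begin{enumerate}[(i)]
\item The set $V$ is open, $K\sub V\sub\Om$, and $g_0$ is the inclusion.
\item There is a compact set $S\sub\Om$, called a \emph{support}, such that $\Om\wo S\sub V$ and $g_t=\id$ on $\Om\wo S$ for all $t$.
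\end{enumerate}
The \emph{speed} of the move is the supremum of the Euclidean norm of $\dd_tg_t$. Given a metric $\be$ on $\Om$, the move is \emph{$\eps$-admissible} if its speed is less than $\eps$ and $g_t^*\be\geq e^{-\eps}\be$ for all $t$.
\end{defi}

By injectivity, $g_t(V\cap S)\sub S$. Hence a move of $K\cap\Om'$ in an open subset $\Om'\sub\Om$ extends by the identity to a move of $K$ in $\Om$.

If $g$ is a move of $K$ and $h$ a move of $g_1(K)$, their \emph{concatenation} first runs through $g_t$ and then through $h_t\circ g_1$. It is a move of $K$, defined on the preimage under $g_1$ of the domain of $h$. We reparametrize time such that each piece is stationary near its ends. Concatenating $m$ moves then multiplies the largest speed by at most $2m$. We also need infinite concatenations.

\begin{lemma}[infinite concatenation]\label{le:concat} Let $U\sub\R^n$ be open, $(U_j)_{j\geq1}$ a family of open sets $U_j\Subset U$ that is locally finite in $U$, and $\eps>0$. There are numbers $\eps_j>0$ with the following property.

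Let $K_0\sub U$. For each $j\geq1$ let $h^j$ be a move of $K_{j-1}$ in $U$ with a support in $U_j$ and speed less than $\eps_j$, and put $K_j:=h^j_1(K_{j-1})$. Then running $h^1,h^2,\ldots$ one after the other defines a smooth family of embeddings $h_t:V\to U$, $t\in[0,1]$, of speed less than $\eps$. Here $V$ is an open set containing $K_0$ and $U\wo\bigcup_jU_j$. Each point of $V$ has a neighbourhood whose trajectory meets only finitely many $U_j$.
\end{lemma}

This is proved in the appendix. Theorem \ref{thm:expand} is a consequence of the following local statement.

\begin{prop}[local expansion]\label{prop:local} Let $\Om\sub\R^n$ be open, $\be$ a metric on $\Om$, $K\sub\Om$ null, $C\sub\Om$ compact, and $\eps,L>0$. There exists an $\eps$-admissible move $g$ of $K$ in $\Om$ such that
\[g_1^*\be\geq L\be\quad\textrm{on }g_1^{-1}(C).\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:expand}] Let $\be$ be the Euclidean metric and $\psi:\R^n\to B^n_r$ a diffeomorphism. Enumerate the closed unit lattice cubes as $Q_1,Q_2,\ldots$. Let $C_j$ be the closed cube of side $3$ and $U_j$ the open cube of side $4$ concentric with $Q_j$. Put
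\[L_j:=e\,r^{-2}\max_{x\in Q_j}\Vert d\psi(x)^{-1}\Vert^2.\]
Take $\eps_j\leq2^{-j}$ as in Lemma \ref{le:concat} with $U=\R^n$ and $\eps=1$. Starting with $K_0:=K$, choose $h^j$ recursively by applying Proposition \ref{prop:local} to $U_j$, $K_{j-1}\cap U_j$, $C_j$, $\eps_j$, $L_j$. Let $h$ be the infinite concatenation.

If $h_1(x)\in Q_j$, then the whole trajectory of $x$ lies in $C_j$. Along it, the $j$-th move gains the factor $L_j$ and the other moves together lose at most the factor $e$. Thus $h_1^*\be\geq e^{-1}L_j\be$ at $x$. The map $g:=\psi\circ h_1$ has the required properties.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:local}}

The two stages described in Section \ref{sec:main} are the next two lemmas. For metrics $\be$ and $\gamma=\be(E\cdot,\cdot)$ we write $\det_\be\gamma:=\det E$.

\begin{lemma}[expanding the volume]\label{le:volume} Under the hypotheses of Proposition \ref{prop:local} there exists an $\eps$-admissible move $g$ of $K$ in $\Om$ such that $\det_\be(g_1^*\be)\geq L$ on $g_1^{-1}(C)$.
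\end{lemma}

We say that a move $h$ \emph{follows} a path of metrics $(\be^s)_{s\in[0,1]}$ \emph{up to $\eps$} if its speed is less than $\eps$, and for every $t$ there is an $s$ with
\[h_t^*\be^s\geq e^{-\eps}\be^0,\]
where $s=1$ if $t=1$.

\begin{lemma}[reshaping]\label{le:reshape} Let $n\geq2$ and assume Proposition \ref{prop:local} in dimension $n-1$. Let $\Om\sub\R^n$ be open and $(\be^s)$ a smooth path of metrics on $\Om$ that all have the same volume form and agree outside a compact set. For every null set $K\sub\Om$ and every $\eps>0$ some move of $K$ in $\Om$ follows $(\be^s)$ up to $\eps$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}] For $n=1$ this is Lemma \ref{le:volume}. Let $n\geq2$ and assume the statement in dimension $n-1$. Put $\eta:=\eps/4$. Lemma \ref{le:volume} gives an $\eta$-admissible move $g$, with domain $V$ and support $S$, such that $\det_\be(g_1^*\be)\geq L^n$ on $g_1^{-1}(C)$. On the open set $U:=g_1(V)$ define a metric $\al$ by
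\[g_1^*\al=e^{-\eta}\be.\]
Then $\al\leq\be$. Hence $\al=\be(E\cdot,\cdot)$, where $E$ is $\be$-self-adjoint and $0<E\leq I$. The function $b:=(\det E)^{1/n}$ satisfies $b\leq1$ on $U$ and $b\leq1/L$ on $U\cap C$. For a smooth function $\si:U\to[0,1]$ put
\[\al_\si:=\be\big(b^\si E^{1-\si}\cdot,\cdot\big).\]
All these metrics have the volume form of $\al=\al_0$, and $\al_\si\leq\be$.

Choose an open set $\Om_0$ with $C\sub\Om_0\Subset\Om$ and a function $\chi\in C_c^\infty(\Om_0,[0,1])$ that equals $1$ on $C$. Then
\begin{equation}\label{eq:round}\al_\chi=b\be\leq\be/L\quad\textrm{on }U\cap C.\end{equation}
Using a partition of unity on $U$, write $\chi|_U=\sum_j\chi_j$ with $0\leq\chi_j\in C_c^\infty(U_j)$. Here the $U_j\Subset U$ are open subsets of $\Om_0$ that form a locally finite family in $U$. Put $\si_j:=\chi_1+\cdots+\chi_j$ and $\si_0:=0$.

Take $\eps_j\leq2^{-j}\eta$ as in Lemma \ref{le:concat}, with $\eta$ in place of $\eps$. Starting with $K_0:=g_1(K)$, we recursively apply Lemma \ref{le:reshape} in $U_j$ and extend by the identity. This gives a move $h^j$ of $K_{j-1}$ that follows the path $s\mapsto\al_{\si_{j-1}+s\chi_j}$ up to $\eps_j$. Let $h$ be the infinite concatenation. Near each point only finitely many steps matter, so multiplying their inequalities gives
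\[h_1^*\al_\chi\geq e^{-\eta}\al,\qquad h_t^*\be\geq e^{-\eta}\al,\quad\forall t.\]
For the second inequality we used that $\al_\si\leq\be$ for all $\si$.

The concatenation of $g$ and $h$ is a move of $K$ in $\Om$ with support $S\cup\overline{\Om_0}$. It is $\eps$-admissible, because $(h_t\circ g_1)^*\be\geq e^{-2\eta}\be$. By \eqref{eq:round} we have $(h_1\circ g_1)^*\be\geq e^{-2\eta}L\be$ on the preimage of $C$. Since $L$ is arbitrary, Proposition \ref{prop:local} follows.
\end{proof}

For Lemma \ref{le:volume} we need the following known result.

\begin{thm}[Monge--Amp\`ere equation]\label{thm:MA} Let $B\sub\R^n$ be an open ball and $\rho$ a Borel function on $B$ that is bounded above and below by positive constants. There is a convex function $v\in C(\overline B)$ that vanishes on $\dd B$ and solves $\det D^2v=\rho$ in the sense of Alexandrov. It satisfies $|v|\leq c_B(\int_B\rho)^{1/n}$, where $c_B$ depends only on $B$. On every open set on which $\rho$ is constant, $v$ is a smooth classical solution.
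\end{thm}

Existence and the estimate are due to Alexandrov. The solution is strictly convex by Caffarelli's theorem \cite{Caf}, and smoothness then follows from the interior regularity theory for strictly convex solutions. See \cite[Chapters 2--4]{Fig}.

\begin{proof}[Proof of Lemma \ref{le:volume}] Choose $\chi\in C_c^\infty(\Om,[0,1])$ that equals $1$ near $C$, and $R$ with $S:=\supp\chi\sub B^n_R$. We view $\be$ as a field of positive definite matrices and extend $\Lambda:=\chi\be^{-1}$ by zero to $\R^n$. Let $m,\de>0$. The constants $c$ and $O(\cdot)$ below do not depend on $m$ and $\de$.

Put $B:=B^n_{R+1}$. For $\eta>0$ choose an open set $V_0$ with $K\cap B\sub V_0\sub B$ and volume at most $\eta/m$. Apply Theorem \ref{thm:MA} with $\rho:=m$ on $V_0$ and $\rho:=\eta$ elsewhere. For small $\eta$ we obtain a convex function $v$ on $B$ with $|v|\leq\de$ that is smooth on $V_0$ and satisfies $\det D^2v=m$ there. For $x\in B^n_R$ let $p(x)$ be a subgradient of $v$ at $x$. Convexity implies $|p|\leq\de$, and $p=\nabla v$ on $V_0\cap B^n_R$. Define
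\[V:=(V_0\cap\Om)\cup(\Om\wo S),\qquad g_t(x):=x+t\Lambda(x)p(x),\]
where $g_t(x):=x$ for $x\notin S$. This is a smooth family on $V\supseteq K$ of speed $O(\de)$. For small $\de$ it takes values in $\Om$.

We check injectivity. Let $g_t(x)=g_t(y)$. We may assume that $x\in S$. Then $y\in B^n_R$ if $\de$ is small, and
\[x-y+t\Lambda(x)\big(p(x)-p(y)\big)=t\big(\Lambda(y)-\Lambda(x)\big)p(y).\]
Taking the inner product with $\be(x)(x-y)$ yields
\[\langle\be(x)(x-y),x-y\rangle+t\chi(x)\langle x-y,p(x)-p(y)\rangle\leq c\de|x-y|^2.\]
The second term is nonnegative, since $v$ is convex. For small $\de$ this forces $x=y$.

On $V\cap S$ we have $dg_t=P_t+O(\de)$, where $P_t:=I+t\chi\be^{-1}D^2v$. The matrix $P_t$ is $\be$-self-adjoint and $P_t\geq I$. In particular $P_t^{-1}$ is uniformly bounded, so $dg_t=(I+O(\de))P_t$. Therefore
\[g_t^*\be\geq(1-c\de)\,\be(P_t\cdot,P_t\cdot)\geq(1-c\de)\be.\]
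Thus $g$ is an $\eps$-admissible move for small $\de$. Moreover, if $\de$ is small and $g_1(x)\in C$, then $\chi(x)=1$. Hence $x\in V_0$ and $\det P_1(x)\geq m/\det\be(x)$. Taking $m$ large proves the lemma.
\end{proof}

Lemma \ref{le:reshape} reduces to the case of a single shear. By an \emph{elementary} matrix we mean a linear map $T=a(\cdot)\xi$ of $\R^n$, where $a\neq0$ is a linear form and $\xi\in\ker a$. It satisfies $T^2=0$.

\begin{lemma}[shear]\label{le:shear} Lemma \ref{le:reshape} holds for every path of the form
\[\be^s=\be\big((I-s\kappa T)\cdot,(I-s\kappa T)\cdot\big),\]
where $\be$ is a metric on $\Om$, $\kappa\in C_c^\infty(\Om)$, and $T$ is elementary.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:reshape}] Write $\be^s=\be^0(M_s\cdot,M_s\cdot)$, where $M_s$ is positive and $\be^0$-self-adjoint. Then $M_s$ is smooth, $\det M_s=1$, $M_0=I$, and $M_s=I$ outside a compact set. Elementary matrices span the space of traceless matrices, so we may choose a basis $T_1,\ldots,T_d$ of this space among them. The map
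\[(x_1,\ldots,x_d)\mapsto(I-x_1T_1)\cdots(I-x_dT_d)\]
is a diffeomorphism from a neighbourhood of $0$ to a neighbourhood of $I$ in $\operatorname{SL}_n(\R)$. For large $m$ and $k=1,\ldots,m$ we can therefore write
\[M_{k/m}=M_{(k-1)/m}(I-\kappa_{k,1}T_1)\cdots(I-\kappa_{k,d}T_d),\]
with $\kappa_{k,i}\in C_c^\infty(\Om)$ and $|\kappa_{k,i}|=O(1/m)$.

Switching on these factors one at a time joins $\be^0$ to $\be^1$ by $md$ paths as in Lemma \ref{le:shear}. Each metric occurring in the $k$-th block is at most $e^{c/m}\be^{k/m}$, with $c$ independent of $k$ and $m$. Fix $m$ with $c/m<\eps/2$. We apply Lemma \ref{le:shear} to the $md$ paths in turn, each time to the current image of $K$ and with error $\eps/(2md)$. The concatenation of the resulting moves follows $(\be^s)$ up to $\eps$.
\end{proof}

The induction hypothesis enters Lemma \ref{le:shear} through the next lemma. It is essential that the set $N$ in it does not depend on $L$.

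\begin{lemma}[expansion near a wall]\label{le:wall} Let $n\geq2$ and assume Proposition \ref{prop:local} in dimension $n-1$. Let $\Om\sub\R^n$ be open, $\be$ a metric on $\Om$, $K\sub\Om$, and $\Sigma$ an affine hyperplane such that $K\cap\Sigma$ is $(n-1)$-negligible. Let $W\sub\Om\cap\Sigma$ be compact and $\eps>0$. There is a neighbourhood $N$ of $W$ in $\Om$ such that for every $L>0$ some $\eps$-admissible move $g$ of $K$ in $\Om$ satisfies $g_1^*\be\geq L\be$ on $g_1^{-1}(N)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:shear}] Write $T=a(\cdot)\xi$ and $S:=\supp\kappa$. Let $\de>0$. By Fubini's theorem there are numbers $a_1<\cdots<a_m$ with gaps less than $\de$, such that $a(S)\sub[a_1,a_m]$ and each $K\cap\{a=a_i\}$ is $(n-1)$-negligible. For every $r>0$ there is a smooth sawtooth function $u:\R\to[-\de,\de]$ with
\[u'=1\quad\textrm{on }[a_1,a_m]\wo\bigcup_i(a_i-r,a_i+r).\]
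Define
\[\Phi_t(x):=x+t\,u(a(x))\,\kappa(x)\,\xi.\]
This map preserves each level set of $a$, and on it differs from the identity by a map with Lipschitz constant $O(\de)$. For small $\de$ it is therefore a diffeomorphism of $\Om$ supported in $S$. The speed of $\Phi$ is $O(\de)$.

Where $u'\circ a=1$, we have $d\Phi_t=I+t\kappa T+O(\de)$. Since $(I-t\kappa T)(I+t\kappa T)=I$, we can fix $\de$ so small, independently of $r$ and $u$, that $\Phi$ has speed less than $\eps/4$ and
\begin{equation}\label{eq:bulk}\Phi_t^*\be^t\geq e^{-\eps/2}\be\quad\textrm{outside }\bigcup_i\big(S\cap\{|a-a_i|\leq r\}\big).\end{equation}

Now choose pairwise disjoint open neighbourhoods $\Om_i\sub\Om$ of the sets $W_i:=S\cap\{a=a_i\}$. Lemma \ref{le:wall}, applied in $\Om_i$ with $\eps/4$, gives neighbourhoods $N_i$ of $W_i$. Fix $r$ such that $S\cap\{|a-a_i|\leq r\}\sub N_i$ for all $i$, and then fix $u$. By compactness there is an $L>0$ with
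\begin{equation}\label{eq:bad}\Phi_t^*\be^t\geq L^{-1}\be\quad\textrm{on }\Om,\quad\forall t.\end{equation}
For this $L$, let $g$ be the move that performs the moves of Lemma \ref{le:wall} in all $\Om_i$ simultaneously. It is $\eps/4$-admissible. Using \eqref{eq:bad} on $g_1^{-1}(\bigcup_iN_i)$ and \eqref{eq:bulk} elsewhere, we obtain $(\Phi_t\circ g_1)^*\be^t\geq e^{-\eps}\be$. Hence the concatenation of $g$ and $\Phi$ follows $(\be^s)$ up to $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:wall}] \emph{Coordinates.} Choose a relatively open set $Y\Subset\Om\cap\Sigma$ that contains $W$. Let $\nu$ be a $\be$-unit normal field along $\Om\cap\Sigma$ and $\be'$ the induced metric on $Y$. For small $r$ the map $(s,y)\mapsto y+s\nu(y)$ identifies $(-r,r)\x Y$ with an open subset of $\Om$. It has bounded derivative, and $\be$ agrees with $ds^2+\be'$ up to a factor $e^{\pm\eps/4}$. After decreasing $\eps$, we may thus assume that
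\[\Om=(-r,r)\x Y,\qquad\be=ds^2+\be'.\]
Norms will refer to this metric. We identify $Y$ with $\{0\}\x Y$.

\emph{Choices that do not depend on $L$.} Let $\eta\in(0,1/2)$ be small. Choose an open set $Y_0\Subset Y$ and a compact set $C\sub Y_0$ with $W\sub\Int C$. Choose $\chi\in C_c^\infty(\Om,[0,1])$ that equals $1$ on $[-r/2,r/2]\x Y_0$, and $0<\ell<\min\{r/2,\eta\}$ with $\ell|d\chi|\leq\eta$. Choose $\tau\in C_c^\infty((-\ell,\ell),[0,1])$ that equals $1$ on $[-\ell/2,\ell/2]$. We put
\[N:=(-\ell/2,\ell/2)\x\Int C.\]

\emph{Choices that depend on $L$.} Let $L'$ be large. Apply Proposition \ref{prop:local} in $Y_0$ and extend by the identity. This gives an $\eta$-admissible move $f_t:V'\to Y$ of $K\cap Y$ with a support in $Y_0$, such that
\[f_1^*\be'\geq L'\be'\textrm{ on }f_1^{-1}(C),\qquad|\dd_tf_t|\max|\tau'|\leq\eta.\]
Choose a smooth function $w:Y\to[0,\ell/L']$ with $\{w>0\}=V'$ and $|dw|\leq\eta$. Choose a smooth nondecreasing function $\theta:\R\to[-1,1]$ with $\theta(x)=x$ for $|x|\leq1/2$ and $\theta(x)=\sign x$ for $|x|\geq1$. The open set
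\[D:=\{(s,y)\in\Om\mid s\neq0\textrm{ or }y\in V'\}\]
contains $K$. On $D$ we define
\[\Theta(s,y):=\begin{cases}\theta(s/w(y)),&\textrm{if }y\in V',\\ \sign s,&\textrm{otherwise.}\end{cases}\]
This function is smooth, because it equals $\sign s$ on $\{|s|>w(y)\}$. It has the sign of $s$ and satisfies $\dd_s\Theta\geq0$. Since $|s|\leq w$ wherever $\theta'(s/w)\neq0$, we also have $|d_y\Theta|\leq\eta\,\dd_s\Theta$.

\emph{First move: opening the wall.} On $D$ put
\[G_t(s,y):=\big(\si_t(s,y),y\big),\qquad\si_t:=s+t\ell\chi\Theta,\qquad\lambda_t:=\dd_s\si_t.\]
We have
\[\lambda_t\geq1-\eta+t\ell\chi\,\dd_s\Theta,\qquad|d_y\si_t|\leq\eta\big(1+t\ell\chi\,\dd_s\Theta\big)\leq2\eta\lambda_t.\]
The function $\si_t(\cdot,y)$ has positive derivative, preserves the sign of $s$, and equals $s$ near $\pm r$. Hence $G$ is a move of $K$ with support $\supp\chi$ and speed at most $\eta$. Its inverse differential is
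\begin{equation}\label{eq:inv}dG_t^{-1}(\hat s,\hat y)=\Big(\lambda_t^{-1}\big(\hat s-d_y\si_t(\hat y)\big),\hat y\Big),\end{equation}
which has norm at most $1+O(\eta)$.

If $y\notin V'$, then $y\in Y_0$, and hence $|\si_1(s,y)|\geq\ell$ for all $s\neq0$. Therefore
\[G_1(D)\sub D':=\{(s,y)\in\Om\mid s\notin\supp\tau\textrm{ or }y\in V'\}.\]

\emph{Second move: expanding along the wall.} On the open set $D'$ put
\[F_t(s,y):=\big(s,f_{t\tau(s)}(y)\big),\]
where $F_t(s,y):=(s,y)$ if $s\notin\supp\tau$. This map preserves $s$ and is an embedding on each slice. Thus $F$ is a move of $G_1(K)$ of speed less than $\eta$. Its differential differs from the block diagonal map $1\oplus df_{t\tau(s)}$ by a term of norm at most $|\tau'|\,|\dd_tf|\leq\eta$. Hence $F_t^*\be\geq(1-O(\eta))\be$. The constants in $O(\eta)$ are absolute. For small $\eta$ the concatenation $g$ of $G$ and $F$ is therefore $\eps$-admissible, for every $L'$.

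\emph{Expansion over $N$.} Suppose that $g_1(s,y)\in N$. Then $|\si_1(s,y)|<\ell/2$, $y\in V'$, and $f_1(y)\in C$. It follows that $y\in Y_0$ and $|s|<\ell/2$, so $\chi=1$ near $(s,y)$. Hence $|\Theta(s,y)|<1/2$, which implies
\[\lambda_1(s,y)=1+\ell/w(y)\geq L'.\]
Moreover, $dF_1=1\oplus df_1(y)$ at $G_1(s,y)$, and $\Vert df_1(y)^{-1}\Vert\leq1/\sqrt{L'}$. By \eqref{eq:inv} we obtain
\[\Vert dg_1(s,y)^{-1}\Vert\leq1/L'+2/\sqrt{L'}.\]
For large $L'$ this is at most $1/\sqrt L$. This proves Lemma \ref{le:wall} and completes the proof of Theorem \ref{thm:expand}.
\end{proof}

\subsection*{Proofs of Corollaries \ref{cor:ham} and \ref{cor:barrier}}

For Corollary \ref{cor:ham}, apply Theorem \ref{thm:approx} to a map $\psi\in\Diff(\R^{2n})$ with $\psi(A)\sub U$.

For Corollary \ref{cor:barrier}, enlarge $C$ to an embedded closed ball $C'$ with $C\sub\Int C'$. Since $A$ is closed and has empty interior, there is a $\psi\in\Diff(M)$ whose inverse shrinks $C'$ into $\Int C'\wo A$. Then $\psi(A)$ has positive distance from $C$, and Theorem \ref{thm:approx} yields $H$. If $C$ is the image of a symplectic embedding of a closed ball, then composing with $(\phi_H^1)^{-1}$ gives such an embedding into $M\wo A$. The statement about the Gromov width follows.\qed

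\medskip
This argument uses Theorem \ref{thm:approx} only in the dimension of $M$. We may therefore use Corollary \ref{cor:barrier} in the induction below.

\subsection*{Proof of Theorem \ref{thm:approx}}

Let $\G(M)$ be the set of those $\psi\in\Diff(M)$ for which the conclusion of Theorem \ref{thm:approx} holds for all closed $n$-negligible sets $A$ and all $\eps>0$. On open subsets of $\R^{2n}$ we use the Euclidean distance. By a \emph{volume preserving isotopy} we mean a compactly supported one that starts at $\id$.

\begin{rmk}[properties of $\G$]\label{rmk:G} The set $\G(M)$ is closed under uniform limits in $\Diff(M)$. It is also closed under composition. To see this, approximate $\psi_1$ on $A$ by $\phi_1$, then approximate $\psi_2$ on the closed $n$-negligible set $\phi_1(A)$, and use that $\psi_2$ is uniformly continuous. Finally, if $\Om\sub M$ is open, then extension by the identity maps $\G(\Om)$ into $\G(M)$.
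\end{rmk}

The theorem follows from two lemmas. In both of them $\Om\sub\R^{2n}$ is an open cube.

\begin{lemma}[volume preserving maps]\label{le:div} If $n\geq2$, assume Theorem \ref{thm:approx} in dimension $2n-2$. The time-1 map of every volume preserving isotopy of $\Om$ lies in $\G(\Om)$.
\end{lemma}

\begin{lemma}[correcting the volume]\label{le:moser} Let $A\sub\Om$ be relatively closed and $(2n-1)$-negligible, $\psi\in\Diff(\Om)$, and $\eps>0$. There is a volume preserving isotopy of $\Om$ whose time-1 map $\Psi$ satisfies $|\Psi-\psi|<\eps$ on $A$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:approx}] We use induction on $n$. Since $n\leq2n-1$, the two lemmas show that $\G(\Om)=\Diff(\Om)$ for every open cube $\Om$. Cover $M$ by Darboux charts that are defined on open cubes and extend to their closures. By the fragmentation lemma \cite[Chapter 2]{Ban}, every element of $\Diff(M)$ is a finite product of elements of the groups $\Diff(\Om)$ of these charts. The theorem now follows from Remark \ref{rmk:G}.
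\end{proof}

The core of Lemma \ref{le:div} is the following special case. We write points of $\R^2\x\R^{2n-2}$ as $(x,z)$, equip this space with the product symplectic form, and denote Hamiltonian vector fields by $X_a$.

\begin{lemma}[twist]\label{le:twist} If $n\geq2$, assume Theorem \ref{thm:approx} in dimension $2n-2$. Let $D\sub\R^2$ and $D'\sub\R^{2n-2}$ be open balls, $a\in C_c^\infty(D)$, and $b\in C_c^\infty(D')$. Then the map
\[T(x,z):=\big(\phi_a^{b(z)}(x),z\big)\]
lies in $\G(D\x D')$.
\end{lemma}

\begin{proof} Let $A\sub D\x D'$ be relatively closed and $n$-negligible, and let $\eps>0$. Write $b=b_1+\cdots+b_m$, where
\[\supp b_j\sub\Int C_j,\qquad C_j\sub B_j\sub D',\]
for closed balls $C_j$ and open balls $B_j$ of diameter less than $\eps$. (For $n=1$ all these balls are the point $\R^0$, and $m=1$.) Choose $\de>0$ such that $\de\sum_j\max|b_j|<\eps$, and such that
\[\de':=\de\sum_j\max|X_{b_j}|\]
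is smaller than $\eps$ and than each of the distances from $\supp b_j$ to the complement of $C_j$.

\emph{Choice of the walls.} We view $a$ as a function on $D\x D'$. By Eilenberg's inequality \cite[2.10.25]{Fed}, the set $A\cap\{a=s\}$ is $(n-1)$-negligible for almost every $s$. Choose pairwise disjoint finite sets $Z_1,\ldots,Z_m\sub\R\wo\{0\}$ of such values, each of which cuts the interval $a(D)$ into pieces of length less than $\de$. Let $A_j\sub D'$ be the projection of $A\cap\{a\in Z_j\}$. It is $(n-1)$-negligible. It is also closed in $D'$, since the nonzero level sets of $a$ in $D$ are compact.

\emph{Clearing the walls.} Choose functions $\chi_j\in C_c^\infty(\R\wo\{0\},[0,1])$ with disjoint supports, such that $\chi_j=1$ near $Z_j$. Let $\eta>0$. Corollary \ref{cor:barrier}, applied in $B_j$, gives $F^j\in C_c^\infty([0,1]\x B_j)$ with
\[\int_0^1\max|F^j_t|\,dt<\eta,\qquad\phi^1_{F^j}(A_j)\cap C_j=\emptyset.\]
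(For $n=1$ the set $A_j$ is empty, and we take $F^j=0$.) Define
\[G_t(x,z):=\sum_j\chi_j(a(x))F^j_t(z),\qquad\si:=\phi_G^1.\]
The function $G$ has compact support, and its flow preserves $a$. Along a trajectory only one summand is active. The coordinate $z$ is constant or stays in one ball $B_j$. The coordinate $x$ moves along the flow of $X_a$ for a total time of at most $\eta\max|\chi_j'|$. For small $\eta$ we thus have $\Vert G\Vert<\eps$ and $|\si-\id|<2\eps$.

On $\{a\in Z_j\}$ the map $\si$ acts on $z$ by $\phi^1_{F^j}$. Hence the closed set $\si(A)$ misses the compact set $\{a\in Z_j,\,z\in C_j\}$. So there is an open neighbourhood $I_j\sub\R\wo\{0\}$ of $Z_j$ such that
\begin{equation}\label{eq:clear}\si(A)\cap\{a\in I_j,\,z\in C_j\}=\emptyset.\end{equation}

\emph{The sawtooth flow.} Choose smooth functions $u_j:\R\to[-\de,\de]$ with $u_j(0)=0$ and $u_j'=1$ on $a(D)\wo I_j$. The function
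\[H(x,z):=\sum_ju_j(a(x))\,b_j(z)\]
has compact support in $D\x D'$, and $\Vert H\Vert<2\eps$. Its flow preserves $a$ and is given by
\[\dot x=\Big(\sum_ju_j'(a)\,b_j(z)\Big)X_a(x),\qquad\dot z=\sum_ju_j(a)\,X_{b_j}(z).\]
In particular $|z(t)-z(0)|\leq\de'$ for $t\in[0,1]$.

Consider a trajectory that starts in $\si(A)$, and fix $j$. By \eqref{eq:clear} we have $a\notin I_j$ or $z(0)\notin C_j$. In the first case $u_j'(a)=1$. In the second case $b_j(z(t))=0$ for all $t\in[0,1]$, by the choice of $\de'$. In both cases $u_j'(a)b_j(z(t))=b_j(z(t))$. Summing over $j$, we get
\[\dot x=b(z(t))\,X_a(x).\]
Since $|z(t)-z(0)|<\eps$, it follows that $|\phi_H^1-T|\leq c\eps$ on $\si(A)$, where $c$ depends only on $a$ and $b$. As $T$ is Lipschitz, $|\phi_H^1\circ\si-T|\leq c'\eps$ on $A$, with $c'$ of the same kind. The map $\phi_H^1\circ\si$ is generated by a Hamiltonian of norm less than $3\eps$. Since $\eps$ was arbitrary, the lemma follows.
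\end{proof}

\begin{proof}[Proof of Lemma \ref{le:div}] Let $\X$ be the set of compactly supported smooth vector fields on $\Om$ whose flows lie in $\G(\Om)$ for all times. By Remark \ref{rmk:G} and the Lie--Trotter product formula, $\X$ is a vector space. By Gronwall's inequality it is closed under uniform limits among compactly supported smooth fields.

For $v,w\in\R^{2n}$ and $h\in C_c^\infty(\Om)$ put
\[Y^{v\wedge w}_h:=(\dd_wh)\,v-(\dd_vh)\,w.\]
Suppose that $\om(v,w)=1$. Choose linear symplectic coordinates $(x,z)$ such that $v,w$ is the standard basis of the $x$-plane. By a partition of unity and the Stone--Weierstrass theorem, $h$ is a $C^1$-limit of finite sums of products $a(x)b(z)$, each supported in a product of balls $D\x D'\sub\Om$. For such a product, $Y^{v\wedge w}_{ab}=\pm b(z)X_a(x)$, and this field lies in $\X$ by Lemma \ref{le:twist}. Hence $Y^{v\wedge w}_h\in\X$.

The field $Y^{v\wedge w}_h$ depends linearly on $v\wedge w$, and the bivectors $v\wedge w$ with $\om(v,w)=1$ span $\Lambda^2\R^{2n}$. So $Y^{v\wedge w}_h\in\X$ for all $v,w,h$. Since $H^{2n-1}_c(\Om;\R)=0$, every compactly supported divergence-free field is a finite sum of such fields, and thus lies in $\X$. Finally, the time-1 map of a volume preserving isotopy is a uniform limit of finite compositions of flows of such autonomous fields. The lemma follows from Remark \ref{rmk:G}.
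\end{proof}

For Lemma \ref{le:moser} we recall two standard tools.
\begin{itemize}
\item \emph{Moser's argument} \cite{Mos}. Let $\rho_0,\rho_1$ be positive smooth functions with $\rho_1-\rho_0=\operatorname{div}Y$, where $Y$ has compact support. Then the time-1 map of the field $-Y/((1-t)\rho_0+t\rho_1)$ pulls $\rho_1\vol$ back to $\rho_0\vol$. On a connected open set such a $Y$ exists whenever $\rho_1-\rho_0$ has compact support and integral zero.
\item \emph{Bogovski\u{\i}'s operator} \cite[Section III.3]{Gal}. On the cube $\Om$ there is a linear integral operator that assigns to each $f\in C_c^\infty(\Om)$ of integral zero a compactly supported smooth field $Y$ with
\[\operatorname{div}Y=f,\qquad|Y(x)|\leq c_\Om\int_\Om|f(y)|\,|x-y|^{1-2n}\,dy.\]
It takes smooth compactly supported families to such families.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{le:moser}] Write $\psi^*\vol=\rho\vol$. Then $\rho-1$ has integral zero and compact support $S$. Fix $\theta\in C_c^\infty(\Om\wo A)$ with integral $1$. Since $A\cap S$ is a compact null set, there is a $\zeta\in C_c^\infty(\Om,[0,1])$ that equals $1$ near $A\cap S$ and has arbitrarily small integral. Put
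\[f:=\zeta(1-\rho)-\theta\int_\Om\zeta(1-\rho),\qquad\rho':=\rho+f.\]
Then $f$ has integral zero, and $\rho'=1$ near $A$ and outside a compact set.

As $\int\zeta\to0$, the function $f$ stays bounded and tends to $0$ in $L^1$, and eventually $\rho'\geq\frac12\min\rho$. Hence the Bogovski\u{\i} field of $f$ tends to $0$ uniformly. Moser's argument gives $\psi_2\in\Diff(\Om)$, as $C^0$-close to $\id$ as we wish, with $\psi_2^*(\rho\vol)=\rho'\vol$.

The open set $\Om\wo A$ is connected. Indeed, every hyperplane projection of $A$ is null, so the segment between two points of $\Om\wo A$ has arbitrarily close translates that miss $A$. The function $\rho'-1$ has compact support in $\Om\wo A$ and integral zero. Moser's argument therefore gives $\psi_1\in\Diff(\Om\wo A)$ with $\psi_1^*(\rho'\vol)=\vol$. The map $\Psi:=\psi\circ\psi_2\circ\psi_1$ preserves volume. On $A$ it equals $\psi\circ\psi_2$, which we may assume to be $\eps$-close to $\psi$.

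Finally, choose a compactly supported isotopy $\Psi_t$ from $\id$ to $\Psi$. Moser's argument with Bogovski\u{\i}'s operator gives a smooth compactly supported family of diffeomorphisms $\gamma_t$ with $\gamma_t^*\Psi_t^*\vol=\vol$. By linearity of the operator, $\gamma_0=\gamma_1=\id$. Thus $\Psi_t\circ\gamma_t$ is the required isotopy. This completes the proof of Theorem \ref{thm:approx}.
\end{proof}

\appendix
\section{Infinite concatenation of moves}

\begin{proof}[Proof of Lemma \ref{le:concat}] Choose a complete Riemannian metric on $U$, with distance function $d_U$. On each $U_j$ it is comparable to the Euclidean metric. We may therefore choose $\eps_j\leq2^{-j-2}\eps$ so small that the trajectories of every move with a support in $U_j$ and speed less than $\eps_j$ have $d_U$-length at most $2^{-j}$.

We run $h^j$ during the time interval $[1-2^{1-j},1-2^{-j}]$, reparametrized such that it is stationary near the ends and its speed grows by a factor of at most $2^{j+1}$. Let $V$ be the set of points at which all compositions $h^j_1\circ\cdots\circ h^1_1$ are defined. It contains $K_0$ and $U\wo\bigcup_jU_j$.

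Let $x\in V$. The closed $d_U$-ball of radius $2$ around $x$ is compact. Hence there is a $J$ such that this ball misses $U_j$ for all $j>J$. The trajectory of a point within distance $1$ of $x$ stays in the ball for as long as it is defined. For $j>J$ the move $h^j$ is defined on the ball and is the identity there. So near $x$ the infinite concatenation is the concatenation of $h^1,\ldots,h^J$, followed by a stationary family.

It follows that $V$ is open and that $h$ extends smoothly to $t=1$ as a family of local diffeomorphisms of speed at most $\eps/2$. Any two points of $V$ admit a common $J$, so each $h_t$ is injective.
\end{proof}

\end{document}
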